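\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oW}{\overline{W}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oZ}{\overline{Z}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\step}[1]{\par\vspace{0.7em}\noindent\textbf{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\theoremstyle{definition}
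\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{theorem}

\title[Fano varieties with prescribed cohomology]{Smooth Fano varieties with prescribed cohomology of the structure sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of any positive characteristic, and let $a_1,\ldots,a_m$ be nonnegative integers with $m\ge2$. We prove that there is a smooth projective Fano variety $X$ over $k$ with $h^i(X,\cO_X)=a_i$ for $1\le i\le m$ if and only if $a_2\ge a_1$. The variety can be chosen without free rational curves.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The structure sheaf of a complex Fano manifold has no higher cohomology, by the Kodaira vanishing theorem. In positive characteristic, smooth Fano counterexamples to Kodaira vanishing have long been known \cite{LR,Totaro}, but the first one with higher cohomology of the structure sheaf is recent. It is due to Waldron and Witaszek \cite{WW}, who found a smooth Fano fourfold $X$ over $\overline{\mathbb F}_2$ with $h^1(X,\cO_X)=1$. Their example raises the question of which values the numbers $h^i(X,\cO_X)$ can take on a smooth Fano variety.

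We answer this question in every positive characteristic and in any fixed range of degrees. There is exactly one constraint.

\begin{theoremIntro}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $m\ge2$, and let $a_1,\ldots,a_m$ be nonnegative integers. There exists a smooth projective integral Fano variety $X$ over $k$ with
\[
 h^i(X,\cO_X)=a_i\qquad\text{for all }1\le i\le m
\]
if and only if $a_2\ge a_1$. In that case, such an $X$ exists in every sufficiently large dimension.
\end{theoremIntro}

The inequality is a standard consequence of the fact that the Picard scheme has dimension zero, so the content of the theorem is the existence statement. For instance, one can have $h^1=h^2$ as large as one likes with $h^3=\cdots=h^m=0$, or a single class in one chosen degree $2\le i\le m$ and none in the other degrees from $1$ to $m$. For the construction problem for Hodge numbers without the Fano condition, see \cite{Schreieder,vDdBP}.

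Our varieties have dimension much larger than $m$, and we do not control their cohomology in degrees above $m$. Whether one can also make all of that cohomology vanish remains open.

The fourfold of \cite{WW} is not separably uniruled. This property is compatible with every sequence allowed by Theorem~\ref{thm:main}.

\begin{theoremIntro}\label{thm:free}
The varieties in Theorem~\ref{thm:main} can be chosen to have no free rational curves. If $a_1\le1$, they can in addition be chosen to have Picard number one.
\end{theoremIntro}

Let us outline the proof. Consider a positively graded polynomial ring $R$ with a derivation $D$ of degree one such that $D^p=0$. We adjoin many variables $x_i$ with $D(x_i)=-x_i^2$, divide by the resulting action of $\alpha_p\rtimes\bG_m$, and take a general complete intersection $X$ in the quotient. The number and the degree of the equations do not depend on the number of new variables, and so $X$ is eventually Fano. In low degrees, $H^*(X,\cO_X)$ is the cohomology of the complex
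\[
 R_0\xrightarrow{D}R_1\xrightarrow{D^{p-1}}R_p\xrightarrow{D}R_{p+1}\xrightarrow{D^{p-1}}R_{2p}\to\cdots.
\]
This is carried out in Sections~\ref{sec:construction} and~\ref{sec:cohomology}. To reach the bound $a_2=a_1$, we also need to allow for $R$ the ring of functions on a sum of nonpositive line bundles over $\bP^1$. Such a total space usually has the wrong canonical class, and we correct this using an auxiliary Fano variety supplied by the same construction. In Section~\ref{sec:algebras} we write down a nonreduced algebra whose complex has the required cohomology, and replace it by a ring of the allowed kind.

The vector field $\sum x_i^2\,\partial/\partial x_i$, the use of an invariant variable to create a class in $H^1$, and the argument excluding free curves all come from \cite{WW}, where $p=2$. Cutting a quotient down to its free locus is the method of Godeaux and Serre \cite{Serre}; see \cite[Theorem~1.2]{ABM} for nonreduced group schemes. The replacement step in Section~\ref{sec:algebras} is modelled on Tate's adjunction of variables \cite{Tate}, and takes place among the $p$-differential graded algebras studied in \cite{KQ}.

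\section{Graded actions of \texorpdfstring{$\alpha_q$}{alpha q}}\label{sec:actions}

From now on, $k$ is algebraically closed of characteristic $p>0$, and $q>1$ is a power of $p$. Let $G_q=\alpha_q\rtimes\bG_m$ be the group scheme of substitutions $y\mapsto\lambda y+\xi$ with $\xi^q=0$. Set
\[
 \Xi:=k[\xi]/(\xi^q),\qquad \deg\xi=-1.
\]
A $G_q$-module is a graded vector space $M$ with an action of $\alpha_q$ whose coaction $M\to M\otimes\Xi$ preserves degrees. An example is $\Xi$ itself, with the translation action. We write $M(j)_n=M_{n+j}$, and the word \emph{invariant} always refers to $\alpha_q$. In an algebra with an action of $\alpha_q$, every $q$-th power is invariant.

For $q=p$, a $G_p$-module is a graded vector space with an operator $D$ of degree one such that $D^p=0$. An action on an algebra corresponds to a derivation, and $D=\partial/\partial\xi$ on $\Xi$.

\begin{lemma}\label{lem:group}
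Let $M$ be a $G_q$-module.
\begin{enumerate}
\item If $M_n=0$ for $0\le n\le iq$, then $H^i(G_q,M)=0$. A homomorphism $M\to M'$ that is bijective in degrees at most $(i+1)q$ induces an isomorphism on $H^i(G_q,-)$.
\item One has $H^0(G_q,M\otimes\Xi)\simeq M_0$, and $H^i(G_q,M\otimes\Xi)=0$ for $i>0$.
\item If $q=p$, then $H^*(G_p,M)$ is the cohomology of
\[
 M_0\xrightarrow{D}M_1\xrightarrow{D^{p-1}}M_p\xrightarrow{D}M_{p+1}\xrightarrow{D^{p-1}}M_{2p}\to\cdots.
\]
In particular, if $M$ vanishes in negative degrees and $j\ge0$, then $H^i(G_p,M(-jp))\simeq H^{i-2j}(G_p,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\bG_m$ is linearly reductive, $H^i(G_q,M)=H^i(\alpha_q,M)_0$. The degree-zero part of the $i$-th term $M\otimes\Xi^{\otimes i}$ of the Hochschild complex involves only the $M_n$ with $0\le n\le i(q-1)$, which gives (1). Part (2) is the degree-zero part of the fact that $M\otimes\Xi$ is an injective $\alpha_q$-module with invariants isomorphic to $M$; see \cite[I.3--I.4]{Jantzen}. For (3), use the periodic free resolution of $k$ over $k[D]/(D^p)$.
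\end{proof}

We let $G_q$ act on $\bA^1=\Spec k[x]$ through the coordinate $y=1/x$. Thus $x\mapsto x/(\lambda+\xi x)$, which is regular because $\xi$ is nilpotent, and $\deg x=1$. Set
\[
 S:=k[x_1,\ldots,x_N],\qquad y_i:=1/x_i,
\]
with the diagonal action. The next lemma says that these variables contribute no cohomology.

\begin{lemma}\label{lem:variables}
Let $M$ be a $G_q$-module vanishing in negative degrees, and let $j<q$. Then $H^i(G_q,M(j))\simeq H^i(G_q,(M\otimes S)(j))$ for all $i$.
\end{lemma}

\begin{proof}
The ideal $xk[x]$ is the direct sum of the submodules
\[
 x^{lq}\langle1,y,\ldots,y^{q-1}\rangle\simeq\Xi(-lq),\qquad l\ge1.
\]
Moreover, $S=k\oplus\bigoplus_i x_ik[x_i]\otimes k[x_{i+1},\ldots,x_N]$. Hence $M\otimes S$ is the direct sum of $M$ and of modules $M'\otimes\Xi(-lq)$, where $M'$ vanishes in negative degrees. As $M'_{j-lq}=0$, we conclude by Lemma~\ref{lem:group}(2).
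\end{proof}

On the other hand, two variables already suffice to make the action free on an open set.

\begin{lemma}\label{lem:torsor}
Let $V:=\{x_1x_2(x_1-x_2)\ne0\}\subset\bA^2$ and $C:=\bA^1\setminus\{0,1\}$. The function $\bigl(y_1/(y_1-y_2)\bigr)^q$ makes $V$ a $G_q$-torsor over $C$.
\end{lemma}

\begin{proof}
The functions $\delta=y_1-y_2$ and $\rho=y_1/\delta$ identify $V$ with $\bG_m\times C$. The action becomes $(\delta,\rho)\mapsto(\lambda\delta,\rho+\xi/(\lambda\delta))$. On points with values in any $k$-algebra, this is simply transitive on the nonempty fibres of the faithfully flat map $(\delta,\rho)\mapsto\rho^q$.
\end{proof}

\section{The construction}\label{sec:construction}

The input for the construction is a variety of the following kind.

\begin{definition}\label{def:admissible}
Let $W$ be a smooth variety with an action of $G_q$. Set $R:=H^0(W,\cO_W)$ and $\oW:=\Spec R$. We call $W$ \emph{admissible} if:
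\begin{enumerate}
\item[(a)] $R$ is finitely generated, $R_0=k$, and $R_n=0$ for $n<0$;
\item[(b)] $W\to\oW$ is projective and birational, and $\omega_W^{-1}$ is ample;
\item[(c)] $W$ is a finite union of $G_q$-stable locally closed subvarieties $W_\sigma$, each of which is mapped smoothly onto a smooth $G_q$-stable locally closed subvariety $\oW_\sigma\subset\oW$.
\end{enumerate}
\end{definition}

For example, an affine space on which $G_q$ acts with coordinates of positive degree is admissible. This includes the case of a point.

Fix an admissible $W$, and let $N\ge3$. For $i<j$, put
\[
 \Delta_{ij}:=\bigl(x_ix_j(x_i-x_j)\bigr)^q,\qquad U_{ij}:=\{\Delta_{ij}\ne0\}\subset\bA^N,\qquad U:=\bigcup U_{ij}.
\]
The complement $\Sigma$ of $U$ consists of the points whose nonzero coordinates are all equal. It is a finite union of lines. Let $T\subset R\otimes S$ be the graded ring of invariants. Since $T$ contains all $q$-th powers, it is finitely generated, and $\Proj(R\otimes S)\to\Proj T$ is a finite homeomorphism.

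\begin{proposition}\label{prop:quotient}
There are $G_q$-torsors $W\times U\to Z$ and $\oW\times U\to\oZ$, where $Z$ is a smooth variety, $\oZ$ is open in $\Proj T$, and $Z\to\oZ$ is projective and birational. There is an integer $d_0>0$, independent of $N$, such that for every positive multiple $d$ of $d_0$ the linear system $T_d$ is base point free on $\Proj T$ and defines an immersion of $\oZ$.
\end{proposition}

\begin{proof}
The coordinates $x_i,x_j$ give an equivariant affine morphism $\oW\times U_{ij}\to V$. By Lemma~\ref{lem:torsor} and descent, $\oW\times U_{ij}$ is a torsor over
\[
 \oZ_{ij}:=\Spec T[\Delta_{ij}^{-1}]_0\subset\Proj T.
\]
Let $\oZ$ be the union of these open sets. The projective morphism $W\times U\to\oW\times U$ descends to a morphism $Z\to\oZ$, because the ample line bundle $\omega_W^{-1}$ is linearised. The variety $Z$ is smooth, as it has a faithfully flat cover by a smooth variety.

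\step{The linear system.}
Suppose that $d$ is divisible by $3q$, and by $q$ times the degree of each member of a fixed finite set of homogeneous generators of $R$. Then $T_d$ contains a power of each of these generators and of each $x_i$, so it is base point free.

Descent commutes with fibre products. Hence $\oZ_{ij}$ is the fibre product over $C$ of $(\oW\times V)/G_q$ and $N-2$ copies of $(\bA^1\times V)/G_q$. These two affine varieties do not depend on $N$. Choose finitely many generators of their coordinate rings, and take $d$ so large that multiplication by $\Delta_{12}^{d/3q}$ clears their denominators. Then $T_d/\Delta_{ij}^{d/3q}$ generates the coordinate ring of $\oZ_{ij}$ for all $N,i,j$. Thus $T_d$ defines an immersion of $\oZ$.
\end{proof}

We denote by $\cO(j)$, on $Z$ and on $\oZ$, the line bundle whose local sections are the invariant functions of degree $j$. Over $\oZ_{ij}$, the bundle $\cO(-1)$ is generated by $\delta_{ij}:=y_i-y_j$. We also set
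\[
 \rho_{ij}:=y_i/\delta_{ij},\qquad\gamma_{ij}:=\rho_{ij}^q.
\]
If primes denote the same functions for a second pair $(i',j')$, then
\begin{equation}\label{eq:transition}
 \rho'=\theta\rho+\eta,\qquad \gamma'=\theta^q\gamma+\eta^q,
\end{equation}
where $\theta=\delta/\delta'$ and $\eta=(y_{i'}-y_i)/\delta'$ are invariant of degree zero.

\begin{construction}\label{construction:X}
Let $d$ be a positive multiple of $d_0$, let $c:=\dim W+1$, and choose general $f_1,\ldots,f_c\in T_d$. Define $\oX\subset\oZ$ and $X\subset Z$ to be their zero schemes, so that there is a Cartesian square
\[
\begin{tikzcd}[column sep=large]
 X\ar[r,hook]\ar[d] & Z\ar[d]\\
 \oX\ar[r,hook] & \oZ.
\end{tikzcd}
\]
\end{construction}

\begin{proposition}\label{prop:smooth}
The scheme $X$ is nonempty, smooth and projective, of pure dimension $N-2$. The scheme $\oX$ is closed in $\Proj T$, and $\cO_{\oX}(1)$ is ample.
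\end{proposition}

\begin{proof}
The variety $\Proj T$ has dimension $c+N-2$, so the $f_l$ have common zeros on it. The complement of $\oZ$ is the image of the cone $\oW\times\Sigma$, and has dimension $c-1$. Since $T_d$ is base point free, the common zeros avoid this complement. Thus $\oX$ is closed in $\Proj T$, and $X$ is nonempty and projective. The bundle $\cO_{\oX}(d)$ is very ample by Proposition~\ref{prop:quotient}.

The strata in Definition~\ref{def:admissible}(c) descend to smooth morphisms $Z_\sigma\to\oZ_\sigma$ between smooth locally closed subvarieties of $Z$ and $\oZ$. By Bertini's theorem for hyperplane sections, $df_1,\ldots,df_c$ are linearly independent on the tangent space of $\oZ_\sigma$ at every point of $\oX\cap\oZ_\sigma$. They are then independent on the tangent space of $Z_\sigma$, and hence on that of $Z$, at every point of $X\cap Z_\sigma$. As the $Z_\sigma$ cover $Z$, the scheme $X$ is smooth of codimension $c$.
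\end{proof}

\begin{proposition}\label{prop:fano}
There is a constant $\kappa$, depending on $W$, $q$ and $d$ but not on $N$, such that $\omega_X^{-1}(-r)$ is ample for every $r\le N-\kappa$.
\end{proposition}

\begin{proof}
Let $Z':=U/G_q$, which is the variety $Z$ attached to a point. The projection $Z\to Z'$ is smooth. We treat its base and its fibres separately.

\step{The base.}
Consider $\varphi\colon U/\bG_m\to Z'$. By Lemma~\ref{lem:torsor}, over $U_{ij}/G_q$ it is the finite flat cover with equation $\rho_{ij}^q=\gamma_{ij}$. Its relative dualising sheaf is generated there by the residue of $d\rho/(\rho^q-\gamma)$. By \eqref{eq:transition}, a change of chart multiplies this generator by $\theta^{1-q}=(\delta'/\delta)^{q-1}$. Hence $\omega_\varphi\simeq\cO(1-q)$. Since $U/\bG_m$ is open in $\bP^{N-1}$, we get
\[
 \varphi^*\omega_{Z'}\simeq\cO(q-1-N).
\]
Taking norms shows that $\omega_{Z'}(N+1-q)$ is a torsion line bundle.

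\step{The fibres.}
The line bundle $\cL:=\omega_{Z/Z'}^{-1}$ is obtained from $\omega_W^{-1}$ by descent, so it is relatively ample over $\oZ$. Choose $l\ge1$ and finitely many homogeneous sections $h_\mu$ generating $\omega_W^{-l}$. Let $n\ge0$ be an upper bound for their degrees. The sections $(h_\mu x_i^{\,n-\deg h_\mu})^q$ are invariant, being $q$-th powers, and they generate $\cL^{lq}(nq)$. Thus $\cL(n)|_X$ is nef. Also, $\cL(n')|_X$ is ample for $n'\gg0$, because $\cO_{\oX}(1)$ is ample. By convexity, it is ample for every $n'>n$.

Adjunction now shows that $\omega_X^{-1}(-r)$ is numerically equivalent to
\[
 \cL(N+1-q-cd-r)|_X,
\]
and we may take $\kappa:=n+q+cd$.
\end{proof}

\section{The cohomology calculation}\label{sec:cohomology}

We first compare the cohomology of $X$ with that of the $G_q$-module $R$.

\begin{proposition}\label{prop:cohomology}
Let $W$ be admissible and let $m\ge0$. Assume that
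\begin{equation}\label{eq:hypothesis}
 H^b(W,\cO_W)_n=0\qquad\text{for }1\le b\le m\text{ and }n\le(m+1)q.
\end{equation}
Fix a sufficiently large multiple $d$ of $d_0$. Then, for all sufficiently large $N$, the scheme $X$ is a smooth integral Fano variety, and
\[
 H^i(X,\cO_X(j))\simeq H^i(G_q,R(j))\qquad\text{for }0\le i\le m\text{ and }0\le j<q.
\]
\end{proposition}

\begin{proof}
Take $N\ge m+c+3$. Since $\Sigma$ has codimension $N-1$ in $\bA^N$, we have $H^0(U,\cO_U)=S$ and $H^b(U,\cO_U)=0$ for $1\le b\le m+c$. For every integer $j$, descent along the torsor $W\times U\to Z$ gives a spectral sequence converging to $H^{i+b}(Z,\cO_Z(j))$. By the K\"unneth formula, its terms with $b\le m+c$ are
\[
 E_2^{i,b}=H^i\bigl(G_q,(H^b(W,\cO_W)\otimes S)(j)\bigr).
\]
Suppose that $0\le j<q$. By \eqref{eq:hypothesis} and Lemma~\ref{lem:group}(1), these terms vanish for $i\le m$ and $1\le b\le m$. Lemma~\ref{lem:variables} therefore gives
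\[
 H^i(Z,\cO_Z(j))\simeq H^i(G_q,R(j))\qquad\text{for }i\le m.
\]

Each $H^b(W,\cO_W)$ is a finitely generated $R$-module. Hence the degrees of $H^b(W,\cO_W)\otimes S$ have a lower bound independent of $N$. By Lemma~\ref{lem:group}(1) and the spectral sequence, if $d$ is large enough, independently of $N$, then
\[
 H^i(Z,\cO_Z(j-ld))=0\qquad\text{for }i\le m+c,\quad j<q,\quad l\ge1.
\]
The Koszul resolution of $\cO_X(j)$ consists of $\cO_Z(j)$ and of sums of copies of $\cO_Z(j-ld)$ in homological degrees $1\le l\le c$. Thus restriction from $Z$ to $X$ is an isomorphism on $H^i(\cO(j))$ for $i\le m$.

In particular, $H^0(X,\cO_X)=k$, so $X$ is connected. It is smooth and Fano for large $N$ by Propositions~\ref{prop:smooth} and~\ref{prop:fano}.
\end{proof}

We now enlarge the supply of rings to which this applies.

\begin{definition}\label{def:D-algebra}
A \emph{$D$-algebra} is a commutative $k$-algebra with a $\bZ^2$-grading, whose components we call \emph{degree} and \emph{twist}, and with a derivation $D$ of degree one and twist zero such that $D^p=0$. Modules over a $D$-algebra are bigraded, and carry an operator $D$ with $D^p=0$ satisfying the Leibniz rule. We write $M^\circ$ for the part of twist zero of $M$, regarded as a $G_p$-module, and set
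\[
 H^i(M):=H^i(G_p,M^\circ).
\]
\end{definition}

\begin{proposition}\label{prop:realisation}
Let $P=k[u_0,u_1,z_1,\ldots,z_s]$ be a polynomial $D$-algebra. Suppose that $u_0,u_1$ have degree $0$ and twist $-1$, and that each $z_j$ has positive degree and twist $e_j\ge0$. Given $m$, Construction~\ref{construction:X} yields smooth integral Fano varieties $X$ of every sufficiently large dimension with
\[
 H^i(X,\cO_X)\simeq H^i(P)\qquad\text{for }i\le m.
\]
If all $e_j$ are zero, then $W$ can be taken to be an affine space.
\end{proposition}

\begin{proof}
If all $e_j$ are zero, apply Proposition~\ref{prop:cohomology} to the affine space $\Spec P^\circ$. Assume from now on that $r:=\sum e_j>0$. We will construct an admissible $G_p$-variety $W$ satisfying \eqref{eq:hypothesis}, together with an equivariant map $P^\circ\to R$ that is bijective in degrees at most $(m+1)p$. This suffices by Proposition~\ref{prop:cohomology} and Lemma~\ref{lem:group}(1).

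\step{An auxiliary Fano variety.}
Choose a power $q$ of $p$ with $q>r(m+1)p$, and apply Propositions~\ref{prop:smooth}, \ref{prop:fano} and~\ref{prop:cohomology} to a point with its action of $G_q$. We obtain a smooth projective variety $B$ on which $\cO_B(1)$ and $\omega_B^{-1}(-r)$ are ample. The Hochschild complex shows that $H^*(G_q,k(j))$ vanishes for $j>0$, and is $k$ in degree zero for $j=0$. Hence
\begin{equation}\label{eq:B}
 H^b(B,\cO_B(j))=0\qquad\text{for }b\le m,\quad0\le j<q,\quad(b,j)\ne(0,0).
\end{equation}

\step{Definition of $W$.}
Set
\begin{gather*}
 \cE:=\cO_Bu_0\oplus\cO_Bu_1\oplus\bigoplus_{i=1}^r\cO_B(1)v_i,\qquad Y:=\Proj_B\Sym\cE,\\
 W:=\Spec_Y\Sym\Bigl(\bigoplus_{j=1}^s\cO_Y(e_j)z_j\Bigr).
\end{gather*}
Give each $v_i$ degree $0$ and twist $-1$. Then the smooth variety $W$ is the quotient of the open subset
\[
 \{(u_0,u_1,v_1,\ldots,v_r)\ne0\}\subset\Spec P\times\Spec_B\Sym\bigl(\cO_B(1)^{\oplus r}\bigr)
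\]
by the copy of $\bG_m$ that defines the twist. The action of $G_p$ on $\Spec P$ commutes with this torus, so it descends to $W$. Writing $P^{[j]}$ for the part of twist $j$, we find by pushing forward to $B$ that
\[
 H^b(W,\cO_W)=\bigoplus_{j\ge0}P^{[j]}\otimes\Sym^j\langle v_1,\ldots,v_r\rangle\otimes H^b(B,\cO_B(j)).
\]
An element of $P$ of degree at most $(m+1)p$ has twist less than $q$. By \eqref{eq:B}, in those degrees we have $R=P^\circ$ and $H^b(W,\cO_W)=0$ for $1\le b\le m$. In particular, $R_0=k$ and $R$ vanishes in negative degrees.

\step{Conditions (a) and (b).}
Choose $l$ such that $\cO_B(l)$ is very ample. Then $\cO_Y(l)$ is globally generated. The functions $hz_j^l$, with $h$ in a basis of $H^0(Y,\cO_Y(le_j))$, define a finite morphism from $W$ to the product of $Y$ with an affine space. Hence $R$ is finitely generated and $W\to\oW$ is projective. Birationality is shown in the next step. The line bundle $\omega_W^{-1}$ is the pullback, under the affine morphism $W\to Y$, of
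\[
 \omega_Y^{-1}\otimes\cO_Y(-r)\simeq\cO_Y(2)\otimes\omega_B^{-1}(-r).
\]
This is ample, because $\cO_Y(1)$ is nef and relatively ample over $B$, and $\omega_B^{-1}(-r)$ is ample on $B$.

\step{Condition (c).}
We use three strata. Let $W_0$ be the zero locus of those $z_j$ with $e_j>0$. These generate the same ideal of $P$ as the elements of positive twist, so $W_0$ is $G_p$-stable. It is the product of $Y$ with $\Spec k[z_j:e_j=0]$, and the map to $\oW$ is the second projection followed by a closed immersion.

Next, let $W_1:=\{v_1=\cdots=v_r=0\}\setminus W_0$. It is the product of $B$ with the smooth open subset of $\Spec P^\circ$ on which some $u_i^{e_j}z_j$ with $e_j>0$ is nonzero. Setting the $v_i$ to zero gives a surjection $R\to P^\circ$. Thus $W_1\to\oW$ is the second projection followed by an immersion.

The remaining nonempty open set $W_2$ is covered by the nonvanishing loci of the global functions $hv_i^{le_j}z_j^l$, where $e_j>0$ and $h\in H^0(B,\cO_B(le_j))$. These loci are affine, so $W_2\to\oW$ is an open immersion. All three strata and their images are $G_p$-stable, and hence $W$ is admissible.
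\end{proof}

\section{Algebras with prescribed cohomology}\label{sec:algebras}

Fix nonnegative integers $a_1,\ldots,a_m$ with $a_2\ge a_1$. We begin by realising the sequence $(a_1,a_1,0,0,\ldots)$.

\begin{construction}\label{construction:order}
Suppose first that $a_1\ge1$. Let $e\ge0$ be the least integer with
\[
 e+1-\Bigl\lfloor\frac{e+1}{p}\Bigr\rfloor=a_1.
\]
It exists because the left side equals $1$ at $e=0$, is unbounded, and increases in steps of $0$ or $1$. Define $D$-algebras
\[
 \Lambda:=k[u_0,u_1,t]\subset\tL:=\Lambda[\epsilon]/(\epsilon^p)
\]
by the following table.
\[
\begin{array}{c|cccc}
 & u_0 & u_1 & t & \epsilon\\ \hline
 \text{degree} & 0 & 0 & 1 & 0\\
 \text{twist} & -1 & -1 & e & e\\
 D & 0 & u_0^{e+1}t & 0 & t
\end{array}
\]
The derivation $D^p$ kills the generators, so it is zero. The element $g:=(u_1^et)^p$ is invariant, of degree $p$ and twist $0$. We define the $D$-subalgebra
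\[
 \Gamma:=\Lambda+g\tL=\Lambda\oplus\bigoplus_{j=1}^{p-1}\Lambda g\epsilon^j\subset\tL.
\]
If $a_1=0$, we instead set $\Lambda=\tL=\Gamma:=k[u_0,u_1]$, with $D=0$.
\end{construction}

\begin{lemma}\label{lem:order}
One has $H^0(\tL)=H^0(\Gamma)=k$ and $H^i(\tL)=0$ for $i>0$. Moreover,
\[
 \dim H^1(\Gamma)=\dim H^2(\Gamma)=a_1,\qquad H^i(\Gamma)=0\quad\text{for }i\ge3.
\]
\end{lemma}

\begin{proof}
If $a_1=0$, then $\tL^\circ=\Gamma^\circ=k$ and the claim is clear. Assume that $a_1\ge1$. We compute with the complex in Lemma~\ref{lem:group}(3).

\step{The algebra $\tL$.}
The element $u_1':=u_1-u_0^{e+1}\epsilon$ is invariant, of degree $0$ and twist $-1$, and
\[
 \tL=k[u_0,u_1']\otimes k[t,\epsilon]/(\epsilon^p).
\]
In the complex of the second factor, every term is a copy of $k[\epsilon]/(\epsilon^p)$, and the maps are alternately $\partial_\epsilon$ and $\partial_\epsilon^{p-1}$. Its cohomology consists of the constants in degree zero. The complex of $\tL$ thus has cohomology $k[u_0,u_1']$ in degree zero only, and the part of twist zero is $k$.

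\step{The quotient $\Lambda/g\Lambda$.}
Put $u:=u_1/u_0$ and $\tau:=u_0^et$, and write $k[u]_{\le n}$ for the span of $1,u,\ldots,u^n$. Then
\[
 \Lambda^\circ=\bigoplus_{j\ge0}k[u]_{\le ej}\,\tau^j,\qquad D=\tau\partial_u,\qquad g=u^{pe}\tau^p.
\]
In each degree $j\ge p$, the quotient $\Lambda^\circ/g\Lambda^\circ$ is therefore $k[u]/(u^{pe})$. Its complex is
\[
 k\xrightarrow{\;0\;}k[u]_{\le e}\xrightarrow{\partial_u^{p-1}}k[u]/(u^{pe})\xrightarrow{\partial_u}k[u]/(u^{pe})\xrightarrow{\partial_u^{p-1}}\cdots.
\]
The space $k[u]/(u^{pe})$ is free of rank $e$ over $k[\partial_u]/(\partial_u^p)$. Hence the complex is exact in degrees at least three, and its space of $2$-cocycles has dimension $e$. The rank of the second map is the number of $0\le n\le e$ with $n\equiv-1\pmod p$, namely $\lfloor(e+1)/p\rfloor$. It follows that
\[
 \dim H^1(\Lambda/g\Lambda)=a_1,\qquad\dim H^2(\Lambda/g\Lambda)=a_1-1.
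\]
The $1$-cocycles are spanned by the $u^n\tau$ with $n\not\equiv-1\pmod p$, and these are already cocycles in $\Lambda$.

\step{The algebra $\Gamma$.}
Consider the exact sequence
\[
 0\to\tL(-p)\xrightarrow{\;g\;}\Gamma\to\Lambda/g\Lambda\to0.
\]
By the first step and Lemma~\ref{lem:group}(3), the cohomology of $\tL(-p)$ is $k$, placed in degree two. By the second step, $H^1(\Gamma)\to H^1(\Lambda/g\Lambda)$ is surjective. Thus all connecting maps vanish, and the lemma follows.
\end{proof}

Call a well-ordered homogeneous basis of a free $\Lambda$-module \emph{triangular} if $D$ sends each basis element into the $\Lambda$-span of the earlier ones.

\begin{lemma}\label{lem:target}
There is a $D$-algebra $A$ over $\Lambda$ with $\dim H^i(A)=a_i$ for $1\le i\le m$. It has a finite triangular basis $1,b_1,\ldots,b_n$, where each $b_j$ has degree at least $p$ and nonnegative twist. If $a_1\le1$, all these twists are zero.
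\end{lemma}

\begin{proof}
Define $G_p$-modules of twist zero by
\[
 K_{2j}:=k(-jp),\qquad K_{2j-1}:=(\Xi/k)(-jp).
\]
For $i\ge2$, the module $K_i$ lives in degrees at least $p$. We claim that the cohomology of $\tL\otimes K_i$ is $k$, placed in degree $i$. For even $i$, this follows from Lemmas~\ref{lem:order} and~\ref{lem:group}(3). For odd $i$, tensor the sequence
\[
 0\to K_{2j}\to\Xi(-jp)\to K_{2j-1}\to0
\]
with $\tL$; the middle term then has no cohomology by Lemma~\ref{lem:group}(2).

Now let $A:=\Gamma\oplus M$ be the square-zero extension of $\Gamma$ by the module
\[
 M:=(\tL\otimes K_2)^{\oplus(a_2-a_1)}\oplus\bigoplus_{i=3}^m(\tL\otimes K_i)^{\oplus a_i}.
\]
It has the required cohomology by Lemma~\ref{lem:order}. For the basis, take $1$, then $g\epsilon,\ldots,g\epsilon^{p-1}$, and then the elements $\epsilon^j\otimes\xi^l$ of each summand of $M$ in lexicographic order. If $a_1=1$, then $e=0$, which gives the last assertion.
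\end{proof}

The algebra $A$ is in general nonreduced. We replace it by a polynomial ring by pushing its relations into higher and higher degree.

\begin{proposition}\label{prop:polynomial}
There is a polynomial $D$-algebra $P$ over $\Lambda$, on finitely many variables of degree at least $p$ and nonnegative twist, such that $H^i(P)\simeq H^i(A)$ for $i\le m$. If $a_1\le1$, the variables have twist zero.
\end{proposition}

\begin{proof}
Call a polynomial $D$-algebra $F$ over $\Lambda$ \emph{good} if its set of variables, which may be infinite, is well ordered and has the following properties. The variables have degree at least $p$ and nonnegative twist, there are finitely many in each degree, and $D$ sends each of them to a polynomial over $\Lambda$ in the earlier ones. The monomials in the variables then form a triangular basis of $F$, where two monomials are compared at the last variable in which their exponents differ.

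We claim that for each $w\ge2p$ there is a good algebra with a decomposition $F=E\oplus I$ into bigraded $D$-stable $\Lambda$-submodules such that:
\begin{enumerate}
\item $I$ is an ideal;
\item $E$ is spanned by a set of monomials which includes all those of degree less than $w$;
\item $H^i(E)\simeq H^i(A)$ for all $i$.
\end{enumerate}

\step{The case $w=2p$.}
Let $F:=\Lambda[z_1,\ldots,z_n]$, and let $I$ be the kernel of the homomorphism $F\to A$ sending $z_j$ to $b_j$. The submodule $E:=\Lambda\oplus\bigoplus\Lambda z_j$ maps bijectively to $A$. Transport the bigrading and the operator $D$ from $A$ to $E$, and extend $D$ to a derivation of $F$. Then $F\to A$ commutes with $D$. The derivation $D^p$ vanishes on $E$, hence on $F$. So $F$ is good, and (1)--(3) hold.

\step{From $w$ to $w+1$.}
Since $I\simeq F/E$, the monomials outside $E$ project to a triangular basis of $I$. Its elements $b$ have degree at least $w$ and nonnegative twist, and there are finitely many in each degree. Consider the $D$-subalgebra
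\[
 A':=F+I\otimes\Xi=F\oplus\bigoplus_{j=1}^{p-1}I\xi^j\ \subset\ F\otimes\Xi.
\]
Its ideal $I\otimes\Xi$ has no cohomology by Lemma~\ref{lem:group}(2), and the quotient is $F/I\simeq E$. Hence $H^i(A')\simeq H^i(A)$ for all $i$.

Form $F'$ by adjoining to $F$ a variable $z_{b,j}$ for each $b$ and each $1\le j\le p-1$. Let $I'$ be the kernel of the $F$-algebra homomorphism $F'\to A'$ sending $z_{b,j}$ to $b\xi^j$. The submodule
\[
 E':=F\oplus\bigoplus_{b,j}\Lambda z_{b,j}
\]
maps bijectively to $A'$, and we make $F'$ a $D$-algebra by transport as before. Place the new variables after the old ones, ordered first by $j$ and then by $b$. We have
\[
 D(b\xi^j)=D(b)\xi^j+jb\xi^{j-1},\qquad\deg z_{b,j}\ge w-p+1\ge p,
\]
so $F'$ is good. A monomial outside $E'$ is divisible by the product of a new variable and one more variable. Its degree is therefore at least $(w-p+1)+p=w+1$. Thus $F'=E'\oplus I'$ satisfies (1)--(3) for $w+1$, which proves the claim.

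\step{Passing to finitely many variables.}
Take $w>(m+1)p$. By induction along the well-ordering, every variable of $F$ belongs to a finite set of variables generating a $D$-stable $\Lambda$-subalgebra. Hence there is such a subalgebra $P$ containing all the variables of degree less than $w$. Both $P$ and $E$ coincide with $F$ in degrees less than $w$. By Lemma~\ref{lem:group}(1),
\[
 H^i(P)\simeq H^i(F)\simeq H^i(E)\simeq H^i(A)\qquad\text{for }i\le m.
\]
Finally, if all $b_j$ have twist zero, then so does every variable introduced above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $a_2\ge a_1$. The algebra $P$ of Proposition~\ref{prop:polynomial} satisfies the hypotheses of Proposition~\ref{prop:realisation}, with $t$ counted among the $z_j$ when $a_1\ge1$. By Lemma~\ref{lem:target}, the resulting Fano varieties have $h^i(X,\cO_X)=a_i$ for $1\le i\le m$.

Conversely, let $X$ be a smooth Fano variety. Then $X$ is rationally chain connected \cite{Campana,KMM}, so its Albanese variety is trivial and its Picard scheme has dimension zero. The completed local ring of the Picard scheme at the origin pro-represents the deformations of $\cO_X$. This problem has tangent space $H^1(X,\cO_X)$ and obstructions in $H^2(X,\cO_X)$. The ring is therefore a quotient of a power series ring in $h^1(X,\cO_X)$ variables by at most $h^2(X,\cO_X)$ equations \cite[Chapter~6]{FGA}. Krull's height theorem gives $h^2(X,\cO_X)\ge h^1(X,\cO_X)$.
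\end{proof}

\section{Rational curves and the Picard number}\label{sec:curves}

It remains to prove Theorem~\ref{thm:free}. Throughout this section, $X$ is a variety as in Proposition~\ref{prop:cohomology}. Recall that a \emph{free} rational curve is a nonconstant morphism $\bP^1\to X$ along which $T_X$ pulls back to a globally generated bundle. As in \cite[Section~5]{WW}, we exclude these by finding a positive line bundle in $\Omega^1_X$.

\begin{proposition}\label{prop:free}
For general $f_1,\ldots,f_c$, there is a nonzero map $\beta\colon\cO_X(q)\to\Omega^1_X$, and $X$ has no free rational curve.
\end{proposition}

\begin{proof}
By \eqref{eq:transition}, we have $d\gamma'=(\delta/\delta')^q\,d\gamma$ on $Z$. Thus the local sections $d\gamma_{ij}\otimes\delta_{ij}^q$ of $\Omega^1_Z(-q)$ glue to a map $\beta\colon\cO_Z(q)\to\Omega^1_Z$. The $p$-th root $\rho_{ij}^{q/p}$ of $\gamma_{ij}$ is not invariant. Hence $\gamma_{ij}$ is not a $p$-th power in $k(Z)$, and $\beta\ne0$.

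\step{Restriction to $X$.}
Let $Z^*\subset Z$ be a dense open set on which $\beta$ does not vanish and $Z\to\oZ$ is an open immersion. The tuples $(z,f_1,\ldots,f_c)$ with $f_l\in T_d$ and $f_l(z)=0$ form a vector bundle over $Z$. It is irreducible, and it dominates $T_d^{\oplus c}$ because $X$ is nonempty. Consider its open subset on which $z\in Z^*$ and the covectors $\beta,df_1,\ldots,df_c$ are independent at $z$. This subset is nonempty, since $T_d$ defines an immersion of $Z^*$ and $c<\dim Z$. So it also dominates $T_d^{\oplus c}$. Consequently, a general $X$ has a dense open subset $X^*\subset Z^*$ on which the induced map $\beta\colon\cO_X(q)\to\Omega^1_X$ does not vanish.

\step{Free curves.}
Suppose that $f\colon\bP^1\to X$ is free. The free deformations of $f$ cover a dense subset of $X$ \cite[II.3]{Kollar}, so we may assume that the image of $f$ meets $X^*$. Then $f$ is not contracted by $X\to\oX$, and $f^*\cO_X(q)$ has positive degree. But $f^*\beta$ is a nonzero map from this line bundle to $f^*\Omega^1_X$, which is a sum of line bundles of nonpositive degree. This is impossible.
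\end{proof}

\begin{proposition}\label{prop:picard}
If $W=\Spec k[z_1,\ldots,z_s]$ with homogeneous variables and $N\ge5$, then $X$ has Picard number one.
\end{proposition}

\begin{proof}
Here $X=\oX$. Substituting $z_j=\zeta_j^{\deg z_j}$ gives a finite surjection $\bP^{s+N-1}\to\Proj T$. The preimage $X'$ of $X$ has dimension $N-2$ and is cut out by $c=s+1$ forms, so it is a complete intersection. By the Grothendieck--Lefschetz theorem \cite[XII, Corollaire~3.7]{SGA2}, every complete intersection of dimension at least three in projective space has Picard group $\bZ$. Pullback along the finite surjection $X'\to X$ is injective on numerical classes of line bundles, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
The first assertion is Proposition~\ref{prop:free}. If $a_1\le1$, then all variables of $P$ other than $u_0,u_1$ have twist zero. Proposition~\ref{prop:realisation} then lets us take $W$ to be an affine space, and Proposition~\ref{prop:picard} applies.
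\end{proof}

\end{document}
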